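# Deterministic integration of convex quartics in quasi-polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the integral $\int_{\mathbb R^d}e^{-V}$, where $V$ is a convex polynomial of degree four. Randomized algorithms approximate this integral in polynomial time. We give a deterministic algorithm that attains relative error $\varepsilon$ in time quasi-polynomial in $d/\varepsilon$ and polynomial in the input length. Convexity is the only hypothesis: $V$ may be dense, badly conditioned and degenerate at its minimum. The same bound holds for the volume of any convex body $\{V\le 0\}$. The main step is a curvature theorem, which states that the Fisher information of the density proportional to $e^{-V}$ agrees with its inverse covariance up to a polylogarithmic factor. From this we deduce that a convex optimization problem over polynomials of polylogarithmic degree determines the integral.

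## 1. Introduction

### 1.1 Deterministic integration in high dimensions

Volumes of convex bodies and integrals of log-concave functions can be approximated in randomized polynomial time (Dyer, Frieze and Kannan, 1991; Applegate and Kannan, 1991). A deterministic algorithm that sees the body only through an oracle needs exponential time (Elekes, 1986; Bárány and Füredi, 1987). This lower bound does not apply to a body or integrand given by a formula, and it is a long-standing question which explicit classes admit efficient deterministic algorithms; see Barvinok (2026, Section 4).

Polynomials provide the most basic such class. For quadratic $V$, the integral of $e^{-V}$ reduces to a determinant. Convex cubics are quadratic, so the first open case is degree four. It contains every convex $\phi^4$ model, on any graph, and every affine section of the unit ball of the Schatten $4$-norm.

We give a quasi-polynomial algorithm for this entire case. Theorem 2 treats the integral and Corollary 1 treats the volume. We know of no earlier deterministic approximation scheme for all convex quartics whose running time is subexponential in $d$. The results do not cover degrees six and higher; see Section 5.

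### 1.2 Adapting to curvature

A standard way to integrate $e^{-V}$ is to centre and rescale it using the mode and the Hessian at the mode (Naylor and Smith, 1982). For a quartic, that Hessian may vanish. We rescale by the covariance instead.

For a general log-concave density, fixing the covariance says nothing about smoothness, as the uniform distribution on a cube shows. Theorem 1 shows that for quartics it controls all derivatives of $V$ of order at least two, in norms that lose only powers of $\log d$. Lemma 1 converts this control into an error bound for an explicit approximation.

### 1.3 Technical approach and related work

Lasserre (2019) and Henrion and Lasserre (2026) give convergent deterministic hierarchies for volumes of polynomial sublevel sets. These do not require convexity, but to our knowledge they do not yield a relative approximation in time subexponential in the dimension. Barvinok (2026) approximates integrals whose exponent is a sum of weakly interacting terms, each involving few coordinates. Gunluk (2026) treats a cube cut by a fixed number of separable convex constraints. We impose no sparsity, separability or smallness condition.

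The proof of Theorem 1 couples a sample from the target with a sample conditioned on a noisy observation of $k$ coordinates. A transport inequality of Bobkov and Ledoux (2000) bounds the cost of this coupling by $k$. Testing the convexity of $V$ along the coupling bounds the third and fourth derivatives by the square root of the Fisher information. The Poincaré inequality gives a bound in the other direction, and the two together close the argument.

The approximation restricts the variational formula of Boué and Dupuis (1998) to polynomial drifts. Its analysis uses several known ideas.

- Covariances are controlled along the stochastic localization of Eldan (2013).
- The first derivative of the optimal process is bounded as in Mikulincer and Shenfeld (2024).
- Higher derivatives are bounded by iterating the Poincaré inequality. For Appell polynomials this device appears in the recent work on the KLS conjecture (Bizeul, Klartag and Lehec, 2026; Balasubramanian and Kasiviswanathan, 2026).
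- Polynomial approximation in $L^4$ is obtained by analytic continuation of the noise operator, as in Mendel and Naor (2014).

Appendix A states the external results that the proofs use.

## 2. Preliminaries

### 2.1 Convex quartics

Throughout, $c$ and $C$ are positive universal constants that may change between occurrences, and $L=\log(3d)$. We write $|\cdot|$ for the Euclidean norm of a vector or tensor, $\|\cdot\|_{\rm op}$ for the operator norm, and $\|\cdot\|_p$ for the $L^p$ norm of a random variable. Square brackets denote contraction. For example, $M[A,A']=\sum M_{ijkl}A_{ij}A'_{kl}$ and $M[x^4]=M[x,x,x,x]$.

A *convex quartic* is a convex polynomial $V:\mathbb R^d\to\mathbb R$ of degree at most four. Convexity is a promise on the input. Put $Z(V)=\int e^{-V}$, and when this is finite let $\mu$ have density $e^{-V}/Z(V)$. With $H=\nabla^2V$, $T=\nabla^3V(0)$ and $M=\nabla^4V$,
$$H(x)=H(0)+T[x]+\tfrac12M[x,x]\succeq0. \tag{2.1}$$

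Letting $x$ tend to infinity along a ray gives $M[x,x]\succeq0$. Hence $x\mapsto M[x^4]$ is convex, and $M[A,A']\ge0$ for $A,A'\succeq0$. Add the two inequalities $M[(x\pm y)^4]\le8M[x^4]+8M[y^4]$ and rescale $x$ and $y$ to obtain
$$0\le M[x,x,y,y]\le3\big(M[x^4]\,M[y^4]\big)^{1/2}. \tag{2.2}$$
El Khadir (2020) proves sharp inequalities of this type.

Let $\mathcal D(x,h)=V(x+h)-V(x)-\langle\nabla V(x),h\rangle$. This equals $\int_0^1(1-t)H(x+th)[h,h]\,dt$, and $H(x+th)[h,h]$ is a nonnegative quadratic in $t$. Equivalence of norms on univariate quadratics gives
$$\big|\nabla^jV(x)[h^j]\big|\le C\,\mathcal D(x,h),\qquad j=2,3,4. \tag{2.3}$$

Suppose $V$ has rational coefficients and encoding length $b\ge d$. If $H(0)+M[I]$ is singular, then (2.1) shows that $V$ is affine along a kernel direction, so $Z(V)=\infty$. Otherwise its least eigenvalue is at least $2^{-b^C}$. Then (2.2) and (2.3) give
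$$|x|^2/R-R\le V(x)\le R(1+|x|^4),\qquad R=2^{b^C}. \tag{2.4}$$
We assume from now on that $Z(V)<\infty$.

### 2.2 Rounded position

A probability measure is *$\kappa$-rounded* if its mean has norm at most $\kappa$ and its covariance lies between $I/\kappa$ and $\kappa I$. It is *isotropic* if it has mean zero and covariance $I$. We only use $1\le\kappa\le16$.

Let $\nu,\nu'$ be log-concave and at total variation distance $\eta$. For affine $f$, Cauchy–Schwarz and (A5) give
$$|\mathbb E_\nu f^2-\mathbb E_{\nu'}f^2|\le C\sqrt\eta\,(\mathbb E_\nu f^2+\mathbb E_{\nu'}f^2).$$
Consequently, for a universal $c_0>0$,
$$\nu\text{ is $\kappa$-rounded and }\eta\le c_0\quad\Longrightarrow\quad\nu'\text{ is $2\kappa$-rounded}. \tag{2.5}$$

### 2.3 The variational approximation

Fix a step size $\Delta$, a number of steps $n$ and a degree $D$, and put $S=n\Delta$. Let $g_1,\dots,g_n$ be independent standard Gaussian vectors in $\mathbb R^d$. For each $i$, let $P_i$ be an $\mathbb R^d$-valued polynomial of degree at most $D$ in $g_1,\dots,g_{i-1}$. Define
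$$\mathcal F(P)=\mathbb E\Big[V\Big(\sum_{i=1}^n(\sqrt\Delta\,g_i+\Delta P_i)\Big)+\frac\Delta2\sum_{i=1}^n|P_i|^2\Big],\qquad \widetilde Z(V)=(2\pi S)^{d/2}e^{-\min_P\mathcal F(P)}. \tag{2.6}$$

The function $\mathcal F$ is a convex polynomial in the coefficients of the $P_i$. It can be written out exactly using Gaussian moments. By (A7), $\widetilde Z(V)\le Z(V)$.

## 3. Theoretical Guarantees

### 3.1 Covariance controls curvature

Define
$$B(x)=1+\sum_{j=2}^4\ \sup_{|u|=1}\big|\nabla^jV(x)[u]\big|.$$
The term with $j=2$ is $\|H(x)\|_{\rm op}$.

**Theorem 1.** *Let $V$ be a convex quartic for which $\mu$ is isotropic. Then*
$$I\preceq\mathbb E_\mu H\preceq CL^CI,\qquad\text{and}\qquad\|B\|_{L^p(\mu)}\le C(pL)^C\quad\text{for all }p\ge1.$$

*Proof.* See Appendix B. ∎

By an affine change of variables, the bound on $B$ also holds when $\mu$ is $16$-rounded. Since $\mathbb E_\mu\nabla V=0$, it follows that all nonconstant coefficients of $V$ are then at most $Cd^C$ in absolute value.

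### 3.2 Approximation error

For $0<\varepsilon\le1/10$, put $N=\lceil d/\varepsilon\rceil$ and $\ell=\log N$.

**Lemma 1.** *There are universal integers $C_1,C_2,C_3$ with the following property. Let $S=N^{C_1}$, $\Delta=N^{-2C_2}$ and $D=\lceil\ell^{C_3}\rceil$. If $V$ is a convex quartic and $\mu$ is $8$-rounded, then*
$$(1-\varepsilon)Z(V)\le\widetilde Z(V)\le Z(V).$$

*Proof.* See Appendix C. ∎

### 3.3 The algorithm

It remains to find a rounded position without sampling. Lemma 1 can itself be used for this.

**Theorem 2.** *There is a deterministic algorithm that, given a rational convex quartic $V$ of encoding length $b$ and $0<\varepsilon\le1/10$, computes $\log Z(V)$ to additive error $\varepsilon$ in time*
$$b^C\exp\big(\log^C(d/\varepsilon)\big).$$

*Proof.* Suppose first that $\mu$ is $8$-rounded. The polynomial $\mathcal F$ has rational coefficients and can be written down in time $b^C(nd)^{CD}$. Its quadratic term and (2.4) confine the minimizer to a ball whose radius has bit length at most $b^C(nd)^{CD}$. The ellipsoid method (Grötschel, Lovász and Schrijver, 1988) therefore minimizes $\mathcal F$ in the stated time, and Lemma 1 applies.

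Next suppose that $\mu$ is $4$-rounded, with mean $m$ and covariance $A$. For $|\theta|\le c$, the measure with potential $V-\langle\theta,\cdot\rangle$ is $8$-rounded. Exponential tails of log-concave measures give
$$\log Z(V-\langle\theta,\cdot\rangle)-\log Z(V)=\langle m,\theta\rangle+\tfrac12A[\theta,\theta]+O(|\theta|^3).$$
Take finite differences with step $c/d^2$, evaluating each term to accuracy $(c/d^2)^3$. This determines $m$ and $A$ accurately enough to find an affine map under which $\mu$ is $2$-rounded.

For general $V$, use the ellipsoid method to move the origin to a point with $V(0)\le\min V+1$. Let $\mu_\lambda$ have potential $V+\lambda|x|^2/2$. By (A6), $\mathbb E_{\mu_\lambda}\lambda|x|^2/2\le d+1$. For $\lambda'=(1-c/d)\lambda$, Jensen's inequality gives
$$\frac{d\mu_\lambda}{d\mu_{\lambda'}}\le\Big(\mathbb E_{\mu_{\lambda'}}e^{-(\lambda-\lambda')|x|^2/2}\Big)^{-1}\le1+c_0.$$

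If $\lambda=2^{b^C}$, then $\mu_\lambda$ is within total variation distance $c_0$ of $N(0,I/\lambda)$, so a rounded position is known. Decrease $\lambda$ by factors $1-c/d$. By (2.5), coordinates that make one measure $2$-rounded make the next $4$-rounded, and the previous paragraph restores the constant $2$.

After $b^C$ steps, (2.4) shows that $\mu_\lambda$ is within $c_0$ of $\mu$, and the first paragraph applies to $\mu$. All covariances along the path have eigenvalues between $2^{-b^C}$ and $2^{b^C}$, so each affine map can be stored with $b^C$ bits. Adding the logarithm of the final Jacobian completes the computation. ∎

## 4. Volumes of Quartic Convex Bodies

If $V$ is homogeneous of degree four, then $\operatorname{vol}\{V\le1\}=Z(V)/\Gamma(1+d/4)$. In general we invert a Laplace transform.

**Corollary 1.** *Let $V$ be a rational convex quartic, given together with a rational point at which $V<0$, with total encoding length $b$. Then $\operatorname{vol}\{V\le0\}$ can be approximated deterministically to relative error $\varepsilon$ in time $b^C\exp(\log^C(d/\varepsilon))$.*

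*Proof.* If $d\le C\ell$, sandwich the body between balls with ratio of radii $Cd^C$ by the ellipsoid method, and count the points of a grid. This takes $b^CN^{Cd}$ steps. Assume from now on that $d\ge C\ell$.

Write $z(\beta)=Z(\beta V)$ and $v(y)=\operatorname{vol}\{V\le y\}$. For the analysis, put the origin at the minimizer. Let $a=-\min V$ and $U=V+a$. By (2.3), each homogeneous part of $U$ is at most $CU$ in absolute value, and
$$U\le\langle x,\nabla U\rangle\le CU. \tag{4.1}$$

*Choice of scale.* Let $\beta_*$ minimize $z$, and rescale $V$ for the moment so that $\beta_*=1$. Then $\mathbb E_\mu V=0$. Since $\mathbb E_\mu\langle x,\nabla U\rangle=d$, (4.1) gives $cd\le a\le d$.

The function $v(y)e^{-y}/z(1)$ is log-concave. It is the density of $V$ plus an independent standard exponential variable. By (A6) it has mean $1$ and variance at most $d+1$, so its value at $1$ is at least $c/\sqrt d$. Convexity gives $v(1)\le(1+1/a)^dv(0)$. Therefore
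$$v(0)\ge c\,d^{-1/2}\min_\beta z(\beta). \tag{4.2}$$

In the original scale, $\beta_*\in[cd/a,d/a]$, and $a$ can be approximated by the ellipsoid method. Also $(\log z)''(\beta)\le d/\beta^2$ by (A6). Searching a grid with Theorem 2 thus finds $\beta$ with $z(\beta)\le2\min z$. Rescale so that this $\beta$ equals $1$. The bound on the second derivative gives $|(\log z)'(1)|\le C\sqrt d$, and hence
$$|z(\zeta)|\le z(\operatorname{Re}\zeta)\le z(1)\exp\big(C+Cd|\zeta-1|^2\big)\qquad\text{for }|\zeta-1|\le\tfrac12. \tag{4.3}$$

*Decay of the transform.* For $\omega>0$ and $0\le\phi\le c\min(\omega,1)$, (4.1) gives
$$\operatorname{Re}\big[(1-i\omega)U(e^{i\phi}x)\big]=U+\omega\phi\langle x,\nabla U\rangle+O\big((1+\omega)\phi^2U\big)\ge(1+\omega\phi/2)\,U.$$
We may therefore rotate each ray of integration through the angle $c\min(\omega,1)$. By (4.1), $U(tx)\le t^CU(x)$ for $t\ge1$, so $Z(\lambda U)\le\lambda^{-cd}Z(U)$ for $\lambda\ge1$. Together with conjugate symmetry, this proves
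$$|z(1-i\omega)|\le z(1)\big(1+c\min(\omega^2,|\omega|)\big)^{-cd}.$$

*Inversion.* Fourier inversion of $v(y)e^{-y}$ gives
$$v(0)=\frac1{2\pi}\int_{\mathbb R}\frac{z(1-i\omega)}{1-i\omega}\,d\omega.$$
By (4.2), restricting to $|\omega|\le\Omega=C\sqrt{\ell/d}$ changes the right side by at most $\varepsilon v(0)/2$. We may assume $8\Omega\le1/2$, so that $|z|\le z(1)e^{C\ell}$ on the disc $|\zeta-1|\le8\Omega$ by (4.3).

Interpolate $z$ at $k$ equally spaced points of $[1-\Omega,1+\Omega]$. On the disc $|\zeta-1|\le\Omega$, Hermite's formula bounds the interpolation error by $z(1)e^{C\ell}(2/7)^k$. On the same disc, errors in the data are amplified by at most $C^k$. It thus suffices to take $k=O(\ell)$ and to evaluate $z$ to relative error $e^{-C\ell}$, which Theorem 2 does in the stated time. ∎

## 5. Discussion and extensions

The running time is quasi-polynomial, and we have not tried to optimize its exponent. We do not know whether polynomial time is possible.

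We also do not know whether Theorem 1 holds in every fixed degree. Its proof uses the fact that the fourth derivative is both constant and convex, so that it can be averaged over a coupling. In degree six, the fourth derivative has neither property. This is the main obstacle to extending Theorem 2.

## Appendix A. External results and two consequences

**(A1) Poincaré inequality.** A log-concave $\nu$ satisfies $\operatorname{Var}_\nu f\le\alpha\,\mathbb E_\nu|\nabla f|^2$ with $\alpha\le CL\|\operatorname{Cov}\nu\|_{\rm op}$ (Klartag, 2023). If its potential has Hessian at least $\delta I$, then one may take $\alpha=1/\delta$ (Brascamp and Lieb, 1976).

**(A2) Matrix moments** (Huang and Tropp, 2021). Under a Poincaré inequality with constant $\alpha$, every smooth symmetric-matrix-valued $F$ satisfies, for $q\ge2$,
$$\big(\mathbb E\operatorname{tr}|F-\mathbb EF|^{2q}\big)^{1/2q}\le Cq\sqrt\alpha\,\Big(\mathbb E\operatorname{tr}\Big[\sum_i(\partial_iF)^2\Big]^q\Big)^{1/2q}.$$
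Here $|\cdot|$ is the matrix absolute value. Applying this to the symmetric dilation of a vector $f$ gives $\|f-\mathbb Ef\|_p\le Cp\sqrt\alpha\,\|\nabla f\|_p$ for $p\ge4$.

**(A3) Transport** (Bobkov and Ledoux, 2000; Cordero-Erausquin, 2017). For every $\nu$ with finite relative entropy, there is a coupling $X\sim\mu$, $Y\sim\nu$ with $\mathbb E\,\mathcal D(X,Y-X)\le\mathrm{KL}(\nu\,\|\,\mu)$.

**(A4) Convex order** (Hargé, 2004). If $Y$ is centred and its potential has Hessian at least $\delta I$, then $\mathbb Ef(Y)\le\mathbb Ef(g/\sqrt\delta)$ for convex $f$ and standard Gaussian $g$.

**(A5) Polynomial moments** (Carbery and Wright, 2001). Under a log-concave measure, polynomials of degree at most four satisfy $\|f\|_8\le C\|f\|_1$.

**(A6) Energy** (see Fradelizi, Madiman and Wang, 2016). For any convex $V$ with $Z(V)<\infty$, we have $\mathbb E_\mu V\le\min V+d$ and $\operatorname{Var}_\mu V\le d$.

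**(A7) Variational formula** (Boué and Dupuis, 1998; Lehec, 2013). For a Brownian motion $W$,
$$-\log\mathbb Ee^{-V(W_S)}=\min_u\ \mathbb E\Big[V\Big(W_S+\int_0^Su_t\,dt\Big)+\frac12\int_0^S|u_t|^2dt\Big],$$
where $u$ ranges over adapted square-integrable drifts. Put $V_s(z)=-\log\mathbb Ee^{-V(z+\sqrt s\,g)}$. The minimizer is the Föllmer drift $u_t=-\nabla V_{S-t}(X_t)$, where $X_t=W_t+\int_0^tu$. The endpoint $X_S$ has law $\mu^S\propto e^{-|x|^2/2S}\mu$, and given $X_S$ the path is a Brownian bridge. Moreover $u_t=-\mathbb E[\nabla V(X_S)\mid W_{[0,t]}]$.

**(A8) Complex noise** (Weissler, 1979). Let $U_z$ multiply the Hermite component of degree $k$ by $z^k$. There is $r>0$ such that $U_z$ is a contraction on complex Gaussian $L^4$, in every dimension, for all $z$ in the convex hull of $\{1\}\cup\{|z|\le r\}$.

For a smooth vector-valued map $f$, define
$$[f]_j=\frac1{j!}\sup_{|u|=1}\big|\nabla^j\langle u,f\rangle\big|.$$
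This is the operator norm of a Taylor coefficient. Operator norms multiply under tensor products, and symmetrization is a contraction, so
$$[f\circ G]_j\le\sum_{r=1}^j[f]_r\sum_{j_1+\dots+j_r=j}\ \prod_{i=1}^r[G]_{j_i},\qquad j_i\ge1. \tag{A.9}$$

**Lemma 2.** *Let $\nu$ have Poincaré constant $\alpha$, and let $m(\theta)$ be the mean of the measure proportional to $e^{\langle\theta,x\rangle}\nu$. Then $[m]_j\le\alpha^{(j+1)/2}$ at $\theta=0$, for $j\ge1$.*

*Proof.* Expand the density of the tilted measure as $\sum_j\langle R_j(x),\theta^{\otimes j}\rangle$, with $R_j$ symmetric. Then $R_0=1$ and $\mathbb E_\nu R_j=0$ for $j\ge1$. For a symmetric $j$-tensor $\Xi$, we have $\nabla\langle R_j,\Xi\rangle=\Xi[R_{j-1}]$. Applying the Poincaré inequality $j$ times gives $\|\langle R_j,\Xi\rangle\|_2\le\alpha^{j/2}|\Xi|$. Pair this with $\langle u,x\rangle$, whose variance is at most $\alpha$ for unit $u$. ∎

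Given $Y\sim\nu$ and an independent Brownian motion $W$, let $\nu_t$ be the conditional law of $Y$ given $tY+W_t$. Its potential is that of $\nu$, plus $t|x|^2/2$, plus a linear function.

**Lemma 3.** *Let $\nu$ be log-concave and $\kappa$-rounded. With probability at least $1-2d\exp(-c/(tL^3))$, the covariance of $\nu_{t'}$ lies between $I/(2\kappa)$ and $2\kappa I$ for all $t'\le t$.*

*Proof.* The covariance satisfies $dA_t=\sum_iK_i\,d\widetilde W_i-A_t^2\,dt$, where $\widetilde W$ is a Brownian motion and the $K_i$ are the slices of the third cumulant of $\nu_t$ (Eldan, 2013). Stop when $\|A_t-A_0\|_{\rm op}=1/(2\kappa)$. Before that time the drift is bounded, and $\sum_iK_i^2\preceq CL^3I$ by Lemma 2 and (A1).

Let $Q_t$ be the stopped martingale part. The second derivative of $\operatorname{tr}\exp$ at $Q$ in direction $K$ is at most $\operatorname{tr}(K^2e^Q)$. Itô's formula therefore gives $\mathbb E\operatorname{tr}e^{\pm\lambda Q_t}\le d\exp(C\lambda^2L^3t)$. Doob's inequality and optimization over $\lambda$ prove the claim for small $t$. For $t\ge c$ the claim is vacuous after decreasing the constant. ∎

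## Appendix B. Proof of Theorem 1

In this appendix, $a\lesssim a'$ means $a\le CL^Ca'$. Put
$$\bar H=\mathbb E_\mu H=H(0)+\tfrac12M[I],\qquad\Lambda=\|\bar H\|_{\rm op}.$$
The inequality $\bar H\succeq I$ is the Cramér–Rao bound. Both summands of $\bar H$ are positive semidefinite, so for every unit vector $u$ and orthogonal projection $P$,
$$H(0)\preceq\Lambda I,\qquad M[u,u,P]\le2\Lambda. \tag{B.1}$$

### B.1 A coupling

Fix a projection $P$ of rank $k$. Let $Y\sim\mu$, and let $\xi=P(Y+g)$ with $g$ an independent standard Gaussian vector. Since $\operatorname{Cov}\xi=2P$, the mutual information of $Y$ and $\xi$ is at most $k$.

Conditionally on $\xi$, use (A3) to couple the conditional law of $Y$ with $X\sim\mu$. Put $h=Y-X$. Then $X$ is independent of $\xi$, and
$$\mathbb E\,\mathcal D(X,h)\le k,\qquad\mathbb E[h\xi^{\mathsf T}]=P. \tag{B.2}$$

### B.2 The fourth derivative

**Lemma 4.** *We have $M[P,P]\le C\operatorname{rank}P$ for projections $P$, and $|M[A,A']|\lesssim|A||A'|$ for all matrices $A,A'$.*

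*Proof.* Let $\Sigma=\mathbb Ehh^{\mathsf T}$. By (B.2), the second moment matrix of $h-\xi/2$ is $\Sigma-P/2$, so $\Sigma\succeq P/2$. With $h'$ an independent copy of $h$, (2.2) and (2.3) give
$$M[P,P]\le4M[\Sigma,\Sigma]=4\,\mathbb EM[h,h,h',h']\le12\,\mathbb EM[h^4]\le Ck.$$
Since $\mathbb EM[(Pg)^4]=3M[P,P]$, applying (2.2) to independent Gaussian vectors gives $M[P,P']\le C(\operatorname{rank}P\cdot\operatorname{rank}P')^{1/2}$.

Let $A$ be symmetric with $|A|=1$. Work in its eigenbasis, ordered so that the eigenvalues satisfy $|\lambda_i|\le i^{-1/2}$. Then $M[A,A]=\sum_{i,j}\lambda_i\lambda_jM_{iijj}$, and $M_{iijj}\ge0$. Splitting the indices into dyadic blocks gives $|M[A,A]|\le CL^2$. The claim follows by polarization, since $M$ ignores antisymmetric parts. ∎

**Lemma 5.** *For every unit vector $u$, we have $|M[u]|^2\lesssim\Lambda$.*

*Proof.* Let $\Xi$ be a symmetric $3$-tensor with $|\Xi|=1$. The matrix $\rho_{ij}=\sum_{a,a'}\Xi_{iaa'}\Xi_{jaa'}$ is positive semidefinite with trace one. Put $l_*=\lceil\log_2(2d)\rceil$. For $0\le l<l_*$, let $\Pi_l$ project onto the eigenspaces of $\rho$ with eigenvalue above $2^{-l}$, and let $\Pi_{l_*}=I$. Thus $\Pi_0=0$ and $\operatorname{rank}\Pi_l\le2^l$.

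Telescoping $\Pi_l^{\otimes3}$ splits $\Xi$ into $O(L)$ pieces of norm at most one. After permuting its indices, each piece $\Xi'$ has its first two indices in the range of some $\Pi_l$, and its last index in the range of $\Pi_l-\Pi_{l-1}$.

Take independent $x,y\sim N(0,\Pi_l)$ and put $v=\Xi'[x,y,\cdot]$. Its covariance has trace at most one and operator norm at most $2^{1-l}$. Hence $|\operatorname{Cov}v|\,|\Pi_l|\le\sqrt2$. Given $y$, write $v=A_yx$ with $A_y=A_y\Pi_l$, so that $\mathbb E|A_y|^2\le1$. Wick's formula and Lemma 4 give
$$\mathbb EM[v,v,x,x]=M[\operatorname{Cov}v,\Pi_l]+2\,\mathbb EM[A_y,A_y]\lesssim1.$$
The same bound holds with $y$ in place of $x$. Finally,
$$M[u,\Xi']=\mathbb EM[u,v,x,y]=\tfrac14\,\mathbb E\big(M[u,v,x+y,x+y]-M[u,v,x-y,x-y]\big).$$
The forms $M[x\pm y,x\pm y]$ are positive semidefinite. Cauchy–Schwarz and (B.1) therefore give $|M[u,\Xi']|\lesssim\sqrt\Lambda$. Sum over the pieces. ∎

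### B.3 The average curvature

**Lemma 6.** *If in addition $H(x)\succeq cL^{-4}I$ for all $x$, then $\Lambda\lesssim1$.*

*Proof.* Fix a unit vector $u$ and a projection $P$ of rank $k$, and use the coupling of Section B.1. Strong convexity gives $\mathbb E|h|^2\lesssim k$. By (A4) and Lemma 4, $\mathbb EM[\xi^4]\lesssim k$. Put
$$Q=H(X+\xi)+H(X-\xi)=2H(X)+M[\xi,\xi].$$
Then $\mathbb EQ[u,u]\le6\Lambda$ by (B.1), and $\mathbb EQ[h,h]\lesssim k$ by (2.2), (2.3) and (B.2).

The difference of the two Hessians is $2T[\xi]+2M[X,\xi]$. Applying Cauchy–Schwarz to each Hessian gives
$$\big|\mathbb ET[u,h,\xi]+\mathbb EM[u,h,X,\xi]\big|\lesssim\sqrt{\Lambda k}.$$
By (B.2), the first expectation equals $T[u,P]$. Since $X$ and $\xi$ are independent, $\mathbb E|M[u,X,\xi]|^2\le2|M[u]|^2$. So the second expectation is $\lesssim\sqrt{\Lambda k}$ in absolute value, by Lemma 5. We conclude that
$$|T[u,P]|\lesssim\sqrt{\Lambda k}.$$

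Apply this to spectral projections of $T[u]$. The $k$th largest eigenvalue of either sign has magnitude $\lesssim\sqrt{\Lambda/k}$, and hence $|T[u]|^2\lesssim\Lambda$.

Now let $r(x)=\partial_uV(x)-\langle\bar Hu,x\rangle$. Both $r$ and $\nabla r$ have mean zero. Two applications of (A1) give
$$\mathbb Er^2\lesssim\mathbb E\big|T[u]+M[u,X]\big|^2=|T[u]|^2+|M[u]|^2\lesssim\Lambda.$$
Integration by parts gives $\mathbb E[r(X)X]=u-\bar Hu$, and isotropy bounds the norm of this vector by $\|r\|_2$. Taking $u$ to be a top eigenvector of $\bar H$ yields $\Lambda-1\lesssim\sqrt\Lambda$. ∎

To remove the additional hypothesis, apply Lemma 3 to $\mu$ at time $t=cL^{-4}$. Let $\eta$ be its failure probability, which is as small as we wish when $c$ is small. Outside the failure event, the isotropic image of $\mu_t$ satisfies the hypothesis of Lemma 6, and so $\|\mathbb E_{\mu_t}H\|_{\rm op}\lesssim1$. Since $\mu$ is the average of $\mu_t$, (A5) gives
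$$\bar H[u,u]\le CL^C+\sqrt\eta\,\|H(X)[u,u]\|_2\le CL^C+\tfrac12\bar H[u,u].$$
Thus $\Lambda\lesssim1$ for every isotropic convex quartic.

### B.4 Moments of $B$

Let $v_i$ be orthonormal eigenvectors of $T[u]$, with $|u|=1$. The quadratic $t\mapsto H(tu)[v_i,v_i]$ is nonnegative, so
$$T[u,v_i,v_i]^2\le2H(0)[v_i,v_i]\,M[u,u,v_i,v_i].$$
Summing over $i$ gives $|T[u]|\le2\Lambda\lesssim1$. Lemma 5 gives $|M[u]|\lesssim1$.

Regard $F(x)=\nabla^3V(x)$ as a $d\times d^2$ matrix. Its mean is $T$. Lemmas 5 and 4 give, respectively,
$$\Big\|\sum_i\partial_iF\,\partial_iF^{\mathsf T}\Big\|_{\rm op}\lesssim1,\qquad\Big\|\sum_i\partial_iF^{\mathsf T}\partial_iF\Big\|_{\rm op}\lesssim1.$$
Apply (A2) with $q=p+2L$ to the symmetric dilation of $F$. This bounds the $L^p$ norm of $\|F\|_{\rm op}$ by $C(pL)^C$. Since $\sum_i(\partial_iH)^2=FF^{\mathsf T}$, a second application of (A2) gives the same bound for $\|H\|_{\rm op}$. This completes the proof of Theorem 1. ∎

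## Appendix C. Proof of Lemma 1

We show that the Föllmer drift has small high-order derivatives, and then approximate it by polynomials.

Since $\mathbb E_\mu|x|^2\le Cd$, we can choose $C_1$ so that $\mu^S$ is $16$-rounded, $\mu^S\le2\mu$, and
$$(1-\varepsilon/2)Z(V)\le(2\pi S)^{d/2}\,\mathbb Ee^{-V(W_S)}\le Z(V). \tag{C.1}$$
Write $s=S-t$ and $w_t=\sqrt{1+s}$. Let $\nu_{z,s}$ have potential $V(x)+|x-z|^2/(2s)$, mean $m(z)$ and covariance $A(z)$. Its Poincaré constant is at most $s$, and
$$\nabla V_s(z)=\frac{z-m(z)}s=\mathbb E_{\nu_{z,s}}\nabla V,\qquad\nabla^2V_s(z)=\frac Is-\frac{A(z)}{s^2}\succeq0. \tag{C.2}$$
Fix an integer $J\ge\ell$.

### C.1 Derivatives of the drift in space

**Lemma 7.** *There are random variables $K_t\ge1$ with $\|K_t\|_p\le C(pJ)^C$ for all $p\ge1$, such that at the point $X_t$,*
$$[\nabla V_s]_j\le K_t^j\,w_t^{-j-1},\qquad1\le j\le J.$$

*Proof.* Shifting $z$ by $h$ tilts $\nu_{z,s}$ by $h/s$. Lemma 2 and (C.2) give $[\nabla V_s]_j\le2s^{-(j+1)/2}$. For $s\ge1$ we may therefore take $K_t=4$.

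Let $s<1$ and $\nu=\nu_{z,s}$. Translating the variable of integration gives
$$\nabla V_s(z+h)=\mathbb E_\nu\big[\nabla V(x+h)R(x,h)\big],\qquad R(x,h)=\frac{e^{V(x)-V(x+h)}}{\mathbb E_\nu e^{V(x)-V(x+h)}}. \tag{C.3}$$
Let $R_j(x)$ be the symmetric Taylor coefficients of $R$ in $h$. Then $R_0=1$ and $\mathbb E_\nu R_j=0$ for $j\ge1$. Also $\nabla_xR=-(\nabla V(x+h)-\nabla V(x))R$. For a symmetric $j$-tensor $\Xi$ with values in any Euclidean space, it follows that
$$\big|\nabla\,\Xi[R_j]\big|\le B(x)\sum_{a=1}^{\min(3,j)}\big|\Xi[R_{j-a}]\big|.$$

Put $q=4J$. Let $\rho_j$ be the supremum of $\|\Xi[R_j]\|_{L^{q/j}(\nu)}$ over such $\Xi$ of norm one, with $\rho_0=1$. On the right of the last display, regard the $a$ uncontracted indices as part of the value of $\Xi$. Then (A2) and Hölder's inequality give
$$\rho_j\le Cq\|B\|_{L^q(\nu)}\sum_{a=1}^{\min(3,j)}\rho_{j-a},\qquad\text{so}\qquad\rho_j\le\big(Cq\|B\|_{L^q(\nu)}\big)^j.$$

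Expand (C.3) in $h$. The term containing the undifferentiated $\partial_uV$ is a covariance, and $\operatorname{Var}_\nu\partial_uV\le\|B\|_{L^q(\nu)}^2$. The other terms contain derivatives bounded by $B$. Hence
$$[\nabla V_s]_j\le\|B\|_{L^q(\nu)}\sum_{a=0}^{\min(3,j)}\rho_{j-a}.$$
Take $K_t=(Cq\|B\|_{L^q(\nu)})^2$ at $z=X_t$. The average of $\nu_{X_t,s}$ is $\mu^S\le2\mu$, so Jensen's inequality and Theorem 1 bound its moments. ∎

### C.2 Derivatives of the drift in the noise

Let $g=(g_1,\dots,g_n)$ be the normalized increments of $W$ on the grid of step $\Delta$. Then $W$ is the piecewise linear path determined by $g$, plus independent Brownian bridges. With the bridges fixed, $X_t$ and $u_t$ are smooth functions of $g$. Derivatives of $X_t$ and $u_t$ below are taken in $g$.

**Lemma 8.** *For every $t<S$, we have $\|[u_t]_J\|_2\le(CJ)^{CJ}$.*

*Proof.* The process $\nu_{X_t,s}$ is the process of Lemma 3 for $\mu^S$, at time $1/s-1/S$. Let $\tau$ be the larger of $1$ and the supremum of those $s$ at which its covariance has operator norm above $32$. Lemma 3 gives $\|\tau\|_p\le C(pL)^C$.

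Let $\Psi(t,t')$ be the propagator, from time $t'$ to time $t\ge t'$, of the linear equation $\dot y=-\nabla^2V_s(X_t)y$. By (C.2), the Hessian is always positive semidefinite, and it is at least $(1/s-32/s^2)I$ when $s>\tau$. Integrating gives
$$\|\Psi(t,t')\|_{\rm op}\le C\tau\,w_t^2/w_{t'}^2. \tag{C.4}$$

Put $x_j(t)=[X_t]_j/w_t$. The map from $g$ to the time derivative of the piecewise linear path is an isometry into $L^2$. Therefore
$$x_1(t)\le w_t^{-1}\Big(\int_0^t\|\Psi(t,t')\|_{\rm op}^2\,dt'\Big)^{1/2}\le C\tau.$$
For $2\le j\le J$, variation of constants, (A.9), (C.4) and Lemma 7 give
$$x_j(t)\le C\tau\int_0^t\frac{w_t}{w_{t'}^3}\sum_{r=2}^jK_{t'}^r\sum_{j_1+\dots+j_r=j}\ \prod_{i=1}^rx_{j_i}(t')\,dt'.$$
The kernel $w_t/w_{t'}^3$ has integral at most $2$.

Let $q=20J$, and let $Q\le(CJ)^C$ bound the $L^q$ norms of $2C\tau$ and of every $K_t$. For $r\ge2$ we have $1+r+\sum_i(4j_i-3)\le4j-3$. Induction with the inequalities of Hölder and Minkowski now gives
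$$\sup_t\|x_j(t)\|_{q/(4j-3)}\le c_jQ^{4j-3},\qquad c_1=1,\quad c_j=\sum_{r\ge2}\ \sum_{j_1+\dots+j_r=j}\ \prod_ic_{j_i}.$$
The $c_j$ are the little Schröder numbers, so $c_j\le6^j$. Apply (A.9) once more to $u_t=-\nabla V_s(X_t)$ to obtain $\|[u_t]_J\|_2\le(CQ)^{5J}$. ∎

### C.3 Polynomial approximation

Because $V$ is quartic, we need approximation in $L^4$ and not only in $L^2$.

**Lemma 9.** *Let $f$ be a real function of finitely many independent standard Gaussians. Suppose $\|f\|_8\le a$ and $\|\nabla^Jf\|_2\le a\Gamma^J$, with $\Gamma\ge1$. Then some polynomial $P$ of degree at most $C(J\Gamma)^C$ satisfies $\|f-P\|_4\le2^{1-J}a$.*

*Proof.* Put $\eta=2^{-13}/(J+\Gamma^2)$ and $e=(I-U_{1-\eta})^Jf$. On the Hermite component of degree $k$, the squared multiplier is at most $(\eta k)^J$. Moreover
$$k^J\le(2J)^J+2^Jk(k-1)\cdots(k-J+1),$$
and the falling factorial is the weight of this component in $\|\nabla^Jf\|_2^2$. Hence $\|e\|_2\le2^{-6J}a$. Since $\|e\|_8\le2^Ja$, interpolation gives $\|e\|_4\le2^{-J}a$.

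The function $f-e$ is a linear combination of functions $U_\rho f$ with $0<\rho\le1-\eta$. The absolute values of the coefficients sum to at most $2^J$.

For a small universal $\gamma>0$, the map $\varphi(\zeta)=1-(1-\zeta)^\gamma$ sends the unit disc into the region of (A8). Write $U_{\varphi(\zeta)}f=\sum_kf_k\zeta^k$. Cauchy's estimate gives $\|f_k\|_4\le a$. Since $\varphi(0)=0$, each $f_k$ is a polynomial of degree at most $k$.

Each $\rho$ above equals $\varphi(\zeta)$ for some $0<\zeta\le1-\eta^{1/\gamma}$. Truncating the series at degree $D$ therefore approximates $U_\rho f$ in $L^4$ to within $a\eta^{-1/\gamma}\exp(-D\eta^{1/\gamma})$. This is at most $4^{-J}a$ for some $D\le C(J\Gamma)^C$. ∎

### C.4 Completion of the proof

The coefficient bounds after Theorem 1 give
$$|V(x)-V(y)|\le N^C(1+|x|+|y|)^3|x-y|,\qquad\|u_t\|_8\le\|\nabla V(X_S)\|_8\le N^C. \tag{C.5}$$
We modify the optimal drift of (A7) in three steps.

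First, replace $u_t$ on the $i$th grid interval by its value $u_{(i-1)\Delta}$ at the left endpoint. Since $u$ is a martingale, the quadratic cost does not increase. The endpoint changes by a martingale transform of $u$ with multiplier at most $\Delta$. By Burkholder's inequality, this change has $L^4$ norm at most $N^C\Delta$. By (C.5), a sufficiently large $C_2$ makes the increase in total cost at most $\varepsilon/4$.

Second, replace $u_{(i-1)\Delta}$ by $\Phi_i=\mathbb E[u_{(i-1)\Delta}\mid g]$, which depends only on $g_1,\dots,g_{i-1}$. The endpoint $W_S$ is a function of $g$ and $V$ is convex, so Jensen's inequality shows that the cost does not increase.

Third, approximate each coordinate $f$ of $\Phi_i$. Averaging over the bridges does not increase Sobolev norms. Lemma 8 thus gives $\|\nabla^Jf\|_2\le J!\,(CJ)^{CJ}$, and (C.5) gives $\|f\|_8\le N^C$. Lemma 9 supplies polynomials $P_i$ in $g_1,\dots,g_{i-1}$, of degree at most $CJ^C$, with
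$$\|P_i-\Phi_i\|_4\le N^C2^{-J}.$$
Choose $J=\lceil C\ell\rceil$ with a sufficiently large constant. By (C.5), this last replacement increases the cost by at most $\varepsilon/4$, and the degree is at most $\ell^{C_3}$.

We have shown that $\min_P\mathcal F(P)\le-\log\mathbb Ee^{-V(W_S)}+\varepsilon/2$. Together with (C.1), this gives $\widetilde Z(V)\ge(1-\varepsilon)Z(V)$. The upper bound was noted in Section 2.3. ∎
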